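# Calderón's commutator theorem without geometric hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=\nabla^*\nabla$, where $\nabla$ is any closed gradient satisfying the chain rule on a σ-finite measure space. We prove that
$$\|[\sqrt L,f]\|_{L^p\to L^p}\le C_p\|\nabla f\|_\infty,\qquad 1<p<\infty,$$
with $C_p$ depending only on $p$. No doubling, Poincaré inequality, heat kernel bound, ellipticity or bracket condition is assumed. On $L^2$ we prove the converse, and we extend the estimate, with an absolute constant, to a large class of operators. This contains the commutator theorems of Gimperlein and Goffeng for the Heisenberg calculus.

## 1. Introduction

### Known results

Calderón [Ca] proved that $[\sqrt{-\Delta},f]$ is bounded on $L^p(\mathbb R^n)$ for Lipschitz $f$. Coifman and Meyer [CM] extended this to first-order pseudodifferential operators.

Gimperlein and Goffeng [GG] treated closed manifolds with a bracket-generating hyperplane bundle $H$. For $D\in\Psi^1_H$ and $T\in\Psi^0_H$ in the Heisenberg calculus, they proved
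$$\|[D,f]\|_{L^2\to L^2}\le C_D\|f\|_{\mathrm{Lip}_{CC}},\qquad s_n([T,\psi])\le C_{T,\gamma}\|\psi\|_{C^\gamma_{CC}}\,n^{-\gamma/\nu}.\tag{1.1}$$
Here $CC$ refers to the Carnot–Carathéodory metric, $s_n$ denotes singular values, $0<\gamma\le1$, and $\nu=\dim M+1$.

The strongest later results that I know are the following.

- Chen, Gong, Li, McDonald and Zanin [CGLMZ] proved the $L^p$ commutator estimate on stratified Lie groups for $X_iX_jL^{-1/2}$ and $\sqrt L$, with a converse for the former. Their constants depend on the group.
- Chen, Ding and Hofmann [CDH] treated $\sqrt L$ for uniformly elliptic divergence form operators on $\mathbb R^n$. Their constants depend on $n$ and on the ellipticity. A Dunkl analogue appears in [HLLSW].
- Hytönen [Hy] characterized Schatten properties of commutators of Calderón–Zygmund operators on doubling spaces.

All of these results concern doubling spaces. The estimate does not follow from operator theory alone: boundedness of $[D,f]$ does not imply boundedness of $[|D|,f]$ (McIntosh [Mc]). Chen and Hong [CH] recently showed that Calderón's theorem fails on quantum Euclidean spaces and for operator-valued $f$.

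We show that for scalar functions the chain rule alone suffices.

### Setting

Let $(M,\mu)$ be σ-finite and let $\mathcal H$ be a real separable Hilbert space. A **gradient** is a closed, densely defined operator
$$\nabla:\mathcal F\subset L^2(M;\mathbb R)\to L^2(M;\mathcal H)$$
with the following property. If $u=(u_1,\dots,u_n)\in\mathcal F^n$, and $\Phi\in C^1(\mathbb R^n)$ has bounded derivatives and $\Phi(0)=0$, then
$$\Phi(u)\in\mathcal F,\qquad\nabla\Phi(u)=\sum_i\partial_i\Phi(u)\nabla u_i.$$

Put $L=\nabla^*\nabla$ and $\Lambda=\sqrt L$, so that $\operatorname{Dom}\Lambda=\mathcal F$. Write $\nabla=\mathcal R\Lambda$ for the polar decomposition; $\mathcal R$ is the Riesz transform. We complexify when necessary. Unlabelled norms are $L^2$ norms or $L^2$ operator norms.

A real $f\in L^\infty$ belongs to $\mathrm{Lip}$ if $f\mathcal F\subset\mathcal F$ and there is a field $\nabla f\in L^\infty(M;\mathcal H)$ with
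$$\nabla(fu)=f\nabla u+u\nabla f\qquad(u\in\mathcal F).$$
Complex symbols are handled by taking real and imaginary parts.

The main example is $\nabla=(X_1,\dots,X_r)$ for **arbitrary** smooth real vector fields on a manifold with a smooth positive density, where $\mathcal F$ is the closure of $C_c^\infty$. A bounded measurable function that is $1$-Lipschitz for the Carnot–Carathéodory distance lies in $\mathrm{Lip}$, with $|\nabla f|\le1$. This follows from difference quotients along the flows of $\sum c_jX_j$ and Friedrichs' mollifier lemma.

Other examples are:

- all weighted Riemannian manifolds, complete or not;
- real symmetric, locally uniformly elliptic divergence form operators with measurable coefficients on any open set, with Dirichlet or Neumann conditions;
- the Malliavin gradient on Wiener space.

### Results

**Theorem A.** *For $1<p<\infty$ there is $C_p$, depending only on $p$, such that for every gradient and every $f\in\mathrm{Lip}$,*
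$$\|[\Lambda,f]u\|_p\le C_p\|\nabla f\|_\infty\|u\|_p\qquad(u\in\mathcal F\cap L^p).$$
*Conversely, suppose that a real $f\in L^\infty$ preserves $\mathcal F$ and that $[\Lambda,f]$ is $L^2$-bounded. Then $f\in\mathrm{Lip}$ and $\|\nabla f\|_\infty\le\|[\Lambda,f]\|$.*

To describe more general operators, put
$$t_k=2^k,\qquad R_k=(1+t_k^2L)^{-1},\qquad Q_k=t_k^2LR_k^2\qquad(k\in\mathbb Z).$$
Let $\mathcal S$ be the span of $\ker L$ and the ranges of the projections $1_{[1/n,n]}(L)$. It is a core for $\Lambda$. For $|m|\le1$ and any bounded sequence of operators $S_k$ on $L^2$, set
$$D=\sum_{k\in\mathbb Z}t_k^{-m}Q_kS_kQ_k.\tag{1.2}$$
This series and its formal adjoint $D^\dagger$ converge on $\mathcal S$, because $\|Q_ku\|=O(4^{-|k|})$ there. We interpret $[D,f]$ as the form $\langle fu,D^\dagger v\rangle-\langle Du,fv\rangle$ on $\mathcal S$.

**Theorem B.** *There is an absolute constant $C$ such that, for every gradient, all $\alpha,\beta\in[0,1]$, every $D$ of the form (1.2) with $m=1-\alpha-\beta$, and every $f\in\mathrm{Lip}$,*
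$$\|\Lambda^\alpha[D,f]\Lambda^\beta\|\le C\sup_k\Big(\|S_k\|\,\|\nabla f\|_\infty+t_k^{-1}\|[S_k,f]\|\Big).$$

The right side involves only one scale at a time. For example, suppose that $|\nabla f|\le1$ and $|f(x)-f(y)|\le d(x,y)$. By Schur's test, the supremum is at most $2$ if the $S_k$ have kernels satisfying
$$\sup_{k,x}\int\big(|S_k(x,y)|+|S_k(y,x)|\big)\Big(1+\frac{d(x,y)}{t_k}\Big)d\mu(y)\le1.\tag{1.3}$$

In Section 6 we show that every operator in $\Psi_H^1$ has this form, up to a constant factor and a smoothing operator, and we recover both estimates in (1.1). We also obtain universal bounds for spectral multipliers and singular values.

**What is new** is the absence of all geometric hypotheses and the universality of the constants. To my knowledge, Theorem A is new for general complete Riemannian manifolds, and its independence of the dimension is new even on $\mathbb R^n$. We do not recover the complex-coefficient case of [CDH], the nonlocal Dunkl case, or the characterizations in [Hy].

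### Method

Lemma 1 replaces the $T(1)$ theorem and Carleson measures. It rests on a pointwise inequality for a recursively defined test function, weighted by a running maximum. This is in the spirit of the pathwise martingale inequalities of [BS].

The use of harmonic extensions and paraproducts is classical [Ca, CM]. Step 1 of Section 4 is Stein's convexity argument [St]. The reciprocal weights in Step 3 are modelled on Bellman function proofs of bilinear embeddings, such as [CD].

## 2. Preliminaries

Integrals without an indicated variable are over $(M,\mu)$. Implicit constants are absolute in Sections 2, 3 and 5, and depend only on $p$ in Section 4.

The space $\mathcal F_b=\mathcal F\cap L^\infty$ is an algebra, dense in $\mathcal F$. On it the chain rule holds for every $C^1$ function vanishing at $0$. Since $\nabla$ is closed, $u\mapsto\|\nabla u\|$, extended by $+\infty$ outside $\mathcal F$, is lower semicontinuous on $L^2$. Smooth approximation of the maximum therefore shows that $\mathcal F$ is a lattice, with
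$$\|\nabla\max(u,v)\|^2\le\|\nabla u\|^2+\|\nabla v\|^2.\tag{2.1}$$
For $y,z\in\operatorname{Dom}L\cap L^\infty$ and $\phi\in\mathcal F_b$, the Leibniz rule gives
$$\int\nabla(yz)\cdot\nabla\phi=\int(yLz+zLy-2\nabla y\cdot\nabla z)\,\phi.\tag{2.2}$$

By the chain rule, $\|\nabla u\|^2$ is a Dirichlet form. Hence $e^{-sL}$ preserves positivity and is a contraction on every $L^p$ [FOT, §1.4]. The Hopf–Dunford–Schwartz theorem (see [St]) states that
$$u^*=\sup_{r>0}\frac1r\int_0^re^{-sL}|u|\,ds\qquad\text{satisfies}\qquad\|u^*\|_p\le c_p\|u\|_p\quad(1<p<\infty),$$
where $c_p$ depends only on $p$.

The Poisson semigroup is
$$P_t=e^{-t\Lambda}=\frac1{2\sqrt\pi}\int_0^\infty te^{-t^2/4s}s^{-3/2}e^{-sL}\,ds.$$
It is smooth in $t>0$ as an operator on each $L^p$, $1\le p\le\infty$. The function $s^{-3/2}e^{-1/4s}$ has an integrable decreasing majorant, so $|P_tu|\lesssim u^*$.

For $j\le3$ we have $|t^j\partial_t^j(te^{-t^2/4s})|\lesssim te^{-t^2/16s}$. Consequently
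$$|t^j\partial_t^jP_tu|\lesssim P_\sigma u\qquad(u\ge0,\quad2\sigma\le t\le32\sigma,\quad0\le j\le3).\tag{2.3}$$

## 3. The key lemma

Fix $N$, and let $k$ run over $-N\le k\le N$. Given nonnegative $G_k\in\mathcal F_b$ and $\varepsilon>0$, define
$$g_k=\max_{k\le j\le N}G_j,\qquad w_k=\varepsilon+g_k^2,\qquad\mathcal G=\|g_{-N}\|^2+\sum_kt_k^2\|\nabla G_k\|^2.\tag{3.1}$$
The weights $w_k$ decrease with $k$. We write $\nabla w_k=2g_k\nabla g_k$. By (2.1), $\|\nabla g_k\|^2\le\sum_{j\ge k}\|\nabla G_j\|^2$. Thus
$$\sum_kt_k^2\|\nabla g_k\|^2\le\tfrac43\mathcal G,\qquad\frac{|\nabla w_k|^2}{w_k}\le4|\nabla g_k|^2.\tag{3.2}$$

**Lemma 1.** *Let $h_k\in\mathcal F_b$ satisfy $|h_k|\le g_k^2$ and $\nabla h_k\in L^1$. Suppose that $a_k,b_k\in L^1$ and*
$$t_k^2\int\nabla h_k\cdot\nabla\phi=\int(a_k+b_k)\phi\qquad(\phi\in\mathcal F_b).$$
*Then every measurable field $A:M\to\mathcal H$ with $|A|\le1$ satisfies*
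$$\sum_kt_k\Big|\int A\cdot\nabla h_k\Big|\lesssim\mathcal G+\sum_k\|b_k\|_1+\lim_{\varepsilon\downarrow0}\sum_k\int\frac{h_k^2+t_k^2|\nabla h_k|^2+a_k^2}{w_k}.$$

*Proof.* By σ-finiteness and dominated convergence, we may assume $A\in L^2$. Changing the signs of the triples $(h_k,a_k,b_k)$, we may drop the absolute values on the left.

Fix $\varepsilon$ and put $\eta_k=h_k/w_k$. Then $\eta_k\in\mathcal F_b$ and $|\eta_k|\le1$. Define $\phi_k\in\mathcal F_b$ and fields $B_k$ by
$$\phi_{-N}=0,\qquad\phi_{k+1}=(1-\eta_k^2)\phi_k+t_k\eta_k,\qquad B_k=A-\nabla\phi_k.$$
By induction,
$$|\phi_k|\le\sum_{j<k}t_j|\eta_j|\le t_k.\tag{3.3}$$
The hypothesis, tested with $\phi_k$, gives
$$t_k\int A\cdot\nabla h_k=t_k\int B_k\cdot\nabla h_k+\int(a_k+b_k)\frac{\phi_k}{t_k}.\tag{3.4}$$

*The last term of (3.4).* Since the weights decrease, (3.3) implies
$$w_k^{1/2}|\phi_k|/t_k\le\sum_{j<k}2^{j-k}w_j^{1/2}|\eta_j|.$$
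Young's convolution inequality gives $\sum_kw_k\phi_k^2/t_k^2\le\sum_kh_k^2/w_k$ pointwise. Hence
$$\sum_k\int(a_k+b_k)\frac{\phi_k}{t_k}\le\sum_k\|b_k\|_1+\sum_k\int\frac{a_k^2+h_k^2}{w_k}.\tag{3.5}$$

*The term containing $B_k$.* We argue pointwise. Fix $k$ and abbreviate
$$\eta=\eta_k,\qquad B=B_k,\qquad E=t_k\nabla\eta_k,\qquad Z=t_k\nabla w_k/w_k.$$
Then $t_k\nabla h_k=w_k(E+\eta Z)$. Differentiating the recursion gives
$$B_{k+1}=Y-cE,\qquad Y=(1-\eta^2)B+\eta^2A,\qquad c=1-2\eta\phi_k/t_k.$$
By convexity and (3.3),
$$|Y|^2\le(1-\eta^2)|B|^2+\eta^2,\qquad|c|\le3,\qquad|cY-B|\le3|\eta|(1+|B|).$$
Expanding the square, we obtain
$$|B_{k+1}|^2\le|B|^2-\eta^2|B|^2+\eta^2-2B\cdot E+6|\eta|(1+|B|)|E|+9|E|^2.$$
Therefore
$$\begin{aligned}2B\cdot(E+\eta Z)&\le|B_k|^2-|B_{k+1}|^2-\eta^2|B|^2+2|\eta||B|(3|E|+|Z|)+(|\eta|+3|E|)^2\\&\le|B_k|^2-|B_{k+1}|^2+(3|E|+|Z|)^2+(|\eta|+3|E|)^2.\end{aligned}$$
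The negative term $-\eta^2|B|^2$, produced by the factor $1-\eta_k^2$ in the recursion, has absorbed every error involving $B$.

Multiply by $w_k$, and use $|E|\le t_k|\nabla h_k|/w_k+|Z|$ together with (3.2):
$$2t_kB_k\cdot\nabla h_k\le w_k\big(|B_k|^2-|B_{k+1}|^2\big)+C\,\frac{h_k^2+t_k^2|\nabla h_k|^2}{w_k}+Ct_k^2|\nabla g_k|^2.\tag{3.6}$$
Because the $w_k$ decrease,
$$\sum_kw_k\big(|B_k|^2-|B_{k+1}|^2\big)\le w_{-N}|A|^2\le\varepsilon|A|^2+g_{-N}^2.$$
Sum and integrate (3.6), combine with (3.2), (3.4) and (3.5), and let $\varepsilon\downarrow0$. ∎

## 4. Proof of Theorem A

Put $A=\nabla f$ and assume $|A|\le1$. Let $q=p/(p-1)$. Take nonnegative $u,v\in L^1\cap L^\infty$ with $\|u\|_p=\|v\|_q=1$. Write
$$U_t=P_tu,\qquad U^{(j)}=t^j\partial_t^jU,\qquad\mathcal U=\sum_{j=1}^3|U^{(j)}|+t|\nabla U|+t|\nabla U^{(1)}|.$$
Define $V$, $V^{(j)}$ and $\mathcal V$ from $v$ in the same way. Each $U^{(j)}$ lies in $\operatorname{Dom}L\cap L^\infty$, and $t^2LU^{(j)}=U^{(j+2)}$. Everything proved for $(U,p)$ also holds for $(V,q)$.

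### Step 1. An energy estimate

Take $\delta>0$ if $p\le2$, and $\delta=0$ if $p>2$. For $x\ge0$ let
$$\Phi(x)=(x+\delta)^p-\delta^p-p\delta^{p-1}x,$$
so that $0\le\Phi(x)\le x^p$. The function $F(t)=\int\Phi(U_t)$ takes values in $[0,1]$. Since $\partial_t^2U=LU$,
$$F''(t)=\int\Phi''(U)\big(|\partial_tU|^2+|\nabla U|^2\big)\ge0.$$
A bounded convex function on $(0,\infty)$ is nonincreasing, so $\int_s^\infty(t-s)F''(t)\,dt\le F(s)\le1$. Letting $s\downarrow0$ gives
$$\int_0^\infty\!\!\int(U+\delta)^{p-2}\big(|U^{(1)}|^2+t^2|\nabla U|^2\big)\,d\mu\,\frac{dt}t\lesssim1.\tag{4.1}$$

It follows that $U_t^{p/2}\in\mathcal F_b$ for almost every $t$, and
$$\int_0^\infty\|\nabla U_t^{p/2}\|^2\,t\,dt\lesssim1.\tag{4.2}$$
For $p>2$ this is the chain rule. For $p\le2$, apply lower semicontinuity and Fatou's lemma to $(U_t+\delta)^{p/2}-\delta^{p/2}$, which converges to $U_t^{p/2}$ in $L^2$ as $\delta\downarrow0$.

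### Step 2. The weights

By (4.2) we can choose $\sigma_k\in[t_k/8,t_k/4]$ such that
$$G_k=U_{\sigma_k}^{p/2}+V_{\sigma_k}^{q/2}\in\mathcal F_b,\qquad\sum_kt_k^2\|\nabla G_k\|^2\lesssim1.$$
Fix $N$ and use the notation (3.1). Since $g_{-N}^2\lesssim(u^*)^p+(v^*)^q$, we have $\mathcal G\lesssim1$.

Consider the nested intervals
$$J_k^0=[t_k/2,4t_k],\qquad J_k^1=[3t_k/4,3t_k],\qquad J_k^2=[t_k,2t_k].$$
By (2.3),
$$|U^{(j)}|\lesssim g_k^{2/p},\qquad|V^{(j)}|\lesssim g_k^{2/q}\qquad(t\in J_k^0,\quad0\le j\le3).\tag{4.3}$$

### Step 3. Weighted square functions

Define
$$I_k(t)=\int\big(w_k^{1-2/p}\,\mathcal U^2+w_k^{1-2/q}\,\mathcal V^2\big).$$
We claim that
$$\limsup_{\varepsilon\downarrow0}\sum_{|k|\le N}\int_{t_k}^{2t_k}I_k(t)\frac{dt}t\lesssim1.\tag{4.4}$$
Put $\rho_k=w_k^{1-2/p}$. By symmetry it suffices to bound, for $j=0,1,2$,
$$\Sigma_j=\sum_{|k|\le N}\int_{J_k^j}\int\rho_k\big(|U^{(j+1)}|^2+t^2|\nabla U^{(j)}|^2\big)\,d\mu\,\frac{dt}t.$$

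For $Z=\partial_t^jU$, the equation $\partial_t^2Z=LZ$ gives
$$\tfrac12\partial_t^2\int\rho_kZ^2=\int\rho_k\big(|\partial_tZ|^2+|\nabla Z|^2\big)+\int Z\,\nabla\rho_k\cdot\nabla Z.$$
By (3.2), $|\nabla\rho_k|^2/\rho_k\lesssim w_k^{-2/p}|\nabla g_k|^2$. By (4.3), $Z^2\lesssim t_k^{-2j}w_k^{2/p}$ on $J_k^0$. Cauchy's inequality therefore yields
$$\int\rho_k\big(|\partial_tZ|^2+|\nabla Z|^2\big)\le\partial_t^2\int\rho_kZ^2+Ct_k^{-2j}\|\nabla g_k\|^2\qquad(t\in J_k^0).\tag{4.5}$$

For $j=1,2$, multiply (4.5) by $t_k^{2j+1}\chi_j(t/t_k)$, where $\chi_j\ge0$ is smooth, supported in $J_0^{j-1}$, and equal to $1$ on $J_0^j$. Integrate by parts twice in $t$ and sum over $k$. By (3.2),
$$\Sigma_j\lesssim\Sigma_{j-1}+1.$$
It remains to bound $\Sigma_0$.

If $p\le2$, then (4.3) gives $\rho_k\lesssim(U+\varepsilon^{1/p})^{p-2}$ on $J_k^0$. These intervals have bounded overlap, so $\Sigma_0\lesssim1$ by (4.1).

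If $p>2$, multiply (4.5) with $j=0$ by $t$, and integrate over $J_k^0=[t_{k-1},t_{k+2}]$. Put $Y_k=(2UU^{(1)}-U^2)|_{t=t_k}$. We obtain
$$\Sigma_0\le\int\sum_{|k|\le N}\rho_k(Y_{k+2}-Y_{k-1})+C.$$
Here $|Y_k|\lesssim(u^*)^2$, so the partial sums of $Y_{k+2}-Y_{k-1}$ are $O((u^*)^2)$. Since $p>2$, the positive weights $\rho_k$ decrease. Abel summation and Hölder's inequality give
$$\Sigma_0\lesssim1+\int\rho_{-N}(u^*)^2\le1+\varepsilon^{1-2/p}\|u^*\|_2^2+\|g_{-N}\|_2^{2-4/p}\|u^*\|_p^2.$$
This proves (4.4).

The exponents $1-2/p$ and $1-2/q$ sum to zero, so $\int\mathcal U\mathcal V\le I_k(t)$. Letting $N\to\infty$ in (4.4), we also get
$$\int_0^\infty\!\!\int\mathcal U\mathcal V\,d\mu\,\frac{dt}t\lesssim1.\tag{4.6}$$

### Step 4. Applying the key lemma

Let $h(t)=UV^{(1)}-VU^{(1)}$. Then $h(t)\in\mathcal F_b$ and $\nabla h(t)\in L^1$. By (2.2), $t^2\int\nabla h\cdot\nabla\phi=\int(a+b)\phi$, where
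$$a=UV^{(3)}+U^{(2)}V^{(1)}-VU^{(3)}-V^{(2)}U^{(1)},$$
$$b=-2t^2\big(\nabla U\cdot\nabla V^{(1)}-\nabla V\cdot\nabla U^{(1)}\big).$$
For $t\in[t_k,2t_k]$, (4.3) gives
$$|h|\lesssim g_k^2,\qquad|h|+t|\nabla h|+|a|\lesssim w_k^{1/q}\,\mathcal U+w_k^{1/p}\,\mathcal V,\qquad|b|\lesssim\mathcal U\mathcal V.$$
Since $2/q-1=1-2/p$, it follows that
$$\|b\|_1+\int\frac{h^2+t^2|\nabla h|^2+a^2}{w_k}\lesssim I_k(t).$$

For each $\tau\in[1,2]$, apply Lemma 1 to $h_k=c\,h(\tau t_k)$, where $c=c(p)>0$ is small enough that $|h_k|\le g_k^2$. Integrate in $\tau$. The limit in Lemma 1 is monotone, so it commutes with this integral. Using (4.4) and then letting $N\to\infty$, we conclude that
$$\int_0^\infty\Big|\int A\cdot\nabla h(t)\Big|\,dt\lesssim1.\tag{4.7}$$

### Step 5. The commutator

Set
$$\omega(t)=\langle[\Lambda,f]U_t,V_t\rangle=-\int f\,(U\partial_tV-V\partial_tU).$$
Then
$$\omega'(t)=-\int f\,(ULV-VLU)=-\int A\cdot(U\nabla V-V\nabla U).$$
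Differentiating once more,
$$t\omega''(t)=-\int A\cdot\nabla h(t)-2\int A\cdot\big(U^{(1)}\nabla V-V^{(1)}\nabla U\big).$$
Thus $\int_0^\infty t|\omega''(t)|\,dt\lesssim1$, by (4.6) and (4.7).

Since $f$ is bounded, the spectral theorem shows that $\omega(t)$ and $t\omega'(t)$ tend to $0$ as $t\to\infty$. Hence $\omega(s)=\int_s^\infty(t-s)\omega''(t)\,dt$, and
$$|\langle[\Lambda,f]P_su,P_sv\rangle|\lesssim\|u\|_p\|v\|_q\qquad(s>0).$$

By linearity this holds for all $u,v\in L^1\cap L^\infty$. For fixed $s$ the operator $P_s[\Lambda,f]P_s$ is $L^2$-bounded, so the inequality extends to $u\in L^2\cap L^p$. If also $u\in\mathcal F$, then $P_su\to u$ in $\mathcal F$ as $s\downarrow0$, and $[\Lambda,f]:\mathcal F\to L^2$ is continuous. The upper bound follows by duality.

### The converse

Let $\kappa=\|[\Lambda,f]\|$. By the closed graph theorem, multiplication by $f$ is bounded on $\mathcal F$.

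There is $\rho\in\mathcal F_b$ with $\rho>0$ almost everywhere. Indeed, take $u_n\in\mathcal F$ converging to a strictly positive $L^2$ function, and put $\rho=\sum c_nu_n^2/(1+u_n^2)$ with sufficiently small $c_n>0$. Define
$$A=\big(\nabla(f\rho)-f\nabla\rho\big)/\rho.$$
For $u\in\mathcal F_b$, the Leibniz rule applied to $(fu)\rho=(f\rho)u$ gives $\nabla(fu)=f\nabla u+uA$. This extends to $u\in\mathcal F$ by density. Summing the exponential series gives
$$\nabla(e^{isf}u)=e^{isf}(\nabla u+isuA).$$

On the other hand, $\frac d{ds}e^{-isf}\Lambda e^{isf}u=ie^{-isf}[\Lambda,f]e^{isf}u$. For $s>0$ we therefore have
$$\|\nabla u+isuA\|=\|\Lambda e^{isf}u\|\le\|\Lambda u\|+s\kappa\|u\|.$$
Divide by $s$ and let $s\to\infty$. Then $\|uA\|\le\kappa\|u\|$ on $\mathcal F$, and hence on $L^2$ by Fatou's lemma. Thus $|A|\le\kappa$. ∎

## 5. Proof of Theorem B

Put $\Theta_k=t_k\Lambda R_k$, so that $Q_k=\Theta_k^2=R_k-R_k^2$. We repeatedly use the following consequence of the spectral theorem:
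$$\sum_k\|\theta(t_k\Lambda)u\|^2\lesssim\|u\|^2\qquad\text{if }|\theta(\lambda)|\lesssim\min(\lambda,\lambda^{-1}).\tag{5.1}$$
For a field $A$ with $|A|\le1$, let $Ku=\mathcal R^*(uA)$. Then $\|K\|\le1$, and
$$\langle Ku,\Lambda v\rangle=\int uA\cdot\nabla v$$
for real $u\in L^2$ and $v\in\mathcal F$.

**Lemma 2.** *For $X=K$ and for $X=K^*$,*
$$\sum_k\|\Theta_kXR_ku\|^2\lesssim\|u\|^2.$$

*Proof.* We argue by duality. By density it suffices to consider real $u,v_k\in L^2\cap L^\infty$, with $v_k=0$ for $|k|>N$ and $\|u\|^2=\sum_k\|v_k\|^2=1$.

*The case $X=K$.* By (5.1) we may replace $R_ku$ by $U_k=P_{t_k}u$. With $W_k=R_kv_k$, the sum to be bounded is
$$\sum_k\langle KU_k,\Theta_kv_k\rangle=\sum_kt_k\int A\cdot\nabla(U_kW_k)-\sum_kt_k\int W_kA\cdot\nabla U_k.\tag{5.2}$$
Let
$$e_k=t_k|\nabla U_k|+t_k^2|LU_k|+|W_k|+t_k|\nabla W_k|+t_k^2|LW_k|.$$
The spectral theorem gives $\sum_k\|e_k\|^2\lesssim1$. This bounds the last sum in (5.2).

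For the other sum, apply Lemma 1 with
$$G_k=|U_k|+|W_k|,\qquad h_k=U_kW_k,$$
$$a_k=t_k^2(U_kLW_k+W_kLU_k),\qquad b_k=-2t_k^2\nabla U_k\cdot\nabla W_k.$$
We have $g_{-N}\lesssim u^*+(\sum_kW_k^2)^{1/2}$ and $t_k\|\nabla G_k\|\lesssim\|e_k\|$, so $\mathcal G\lesssim1$. Moreover,
$$|h_k|\le g_k^2,\qquad|h_k|+t_k|\nabla h_k|+|a_k|\le g_ke_k,\qquad|b_k|\le e_k^2.$$
Hence (5.2) is $O(1)$.

*The case $X=K^*$.* Put $z=\sum_k\Theta_kv_k$ and $z_j=\sum_{k>j}\Theta_kv_k$. By (5.1) and duality, $\|z\|\lesssim1$. In the strong operator topology,
$$1-R_k=\sum_{j<k}(R_j-R_{j+1})=\tfrac32\sum_{j<k}\Theta_j\Theta_{j+1}.$$
Therefore
$$\sum_k\langle R_ku,K\Theta_kv_k\rangle=\langle u,Kz\rangle-\tfrac32\sum_j\langle\Theta_{j+1}u,\Theta_jKz_j\rangle.\tag{5.3}$$
The spectral theorem gives
$$\|(1-R_j)\Theta_k\|\le2^{j-k}\quad(k>j),\qquad\|R_j\Theta_k\|\le2^{k-j}\quad(k\le j).$$
By Young's inequality, $\sum_j\|z_j-R_jz\|^2\lesssim1$. The first case, applied to $z$, now gives $\sum_j\|\Theta_jKz_j\|^2\lesssim1$. Thus (5.3) is $O(1)$. ∎

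**Lemma 3.** *For $f\in\mathrm{Lip}$, $0\le\beta\le1$ and $u\in\mathcal S$,*
$$\sum_k\big\|t_k^{-1}[Q_k,f](t_k\Lambda)^\beta u\big\|^2\lesssim\|\nabla f\|_\infty^2\|u\|^2.$$

*Proof.* Assume that $A=\nabla f$ satisfies $|A|\le1$, and suppress the index $k$. For real $u,v$, put $U=Ru$ and $V=Rv$. Then
$$\langle[R,f]u,v\rangle=t^2\big(\langle LU,fV\rangle-\langle fU,LV\rangle\big)=t^2\int A\cdot(V\nabla U-U\nabla V).$$
In other words,
$$t^{-1}[R,f]=RK^*\Theta-\Theta KR.\tag{5.4}$$
Since $[Q,f]=(1-R)[R,f]-[R,f]R$, we obtain
$$t^{-1}[Q,f]=\Theta^2K^*\Theta-(1-R)\Theta KR-RK^*R\Theta+\Theta K(R-\Theta^2),$$
$$t^{-1}[Q,f]\,t\Lambda=\Theta^2K^*(1-R)-(1-R)\Theta K\Theta-RK^*\Theta^2+\Theta KR\Theta.$$
After expansion, each term is a uniformly bounded operator times one of
$$\Theta_k,\qquad\Theta_kK^*,\qquad\Theta_kKR_k,\qquad\Theta_kK^*R_k.$$
So (5.1) and Lemma 2 prove the cases $\beta=0$ and $\beta=1$.

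For $0<\beta<1$ we may assume $u\perp\ker L$. Apply the three lines theorem to
$$\zeta\mapsto\sum_{|k|\le N}\big\langle t_k^{-1}[Q_k,f](t_k\Lambda)^\zeta u,v_k\big\rangle.$$
This function is entire and bounded on $0\le\operatorname{Re}\zeta\le1$. The endpoint estimates apply on the two boundary lines, because $|t_k^{iy}|=1$ and $\|\Lambda^{iy}u\|=\|u\|$. ∎

*Proof of Theorem B.* For $u,v\in\mathcal S$, put $u_k=(t_k\Lambda)^\beta u$ and $v_k=(t_k\Lambda)^\alpha v$. Since $m=1-\alpha-\beta$,
$$\langle[D,f]\Lambda^\beta u,\Lambda^\alpha v\rangle=\sum_kt_k^{-1}\Big\langle\big([Q_k,f]S_kQ_k+Q_k[S_k,f]Q_k+Q_kS_k[Q_k,f]\big)u_k,v_k\Big\rangle.$$
By (5.1), $\sum_k\|Q_ku_k\|^2\lesssim\|u\|^2$ and $\sum_k\|Q_kv_k\|^2\lesssim\|v\|^2$. These bounds and Cauchy–Schwarz handle the middle term. For the outer terms, use in addition Lemma 3 and $[Q_k,f]^*=-[Q_k,f]$. ∎

## 6. Consequences

### Spectral multipliers and singular values

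**Corollary 4.** *Let $\alpha,\beta\in[0,1]$ and $m=1-\alpha-\beta$. Suppose that $\varphi\in C^2(0,\infty)$ satisfies $|\lambda^j\varphi^{(j)}(\lambda)|\le\lambda^m$ for $j=0,1,2$, and set $\varphi(0)=0$. Then, with an absolute constant $C$,*
$$\|\Lambda^\alpha[\varphi(\Lambda),f]\Lambda^\beta\|\le C\|\nabla f\|_\infty,\qquad\|[\mathcal R,f]\Lambda\|\le C\|\nabla f\|_\infty.$$

*Proof.* Choose $\chi\in C_c^\infty(1/2,2)$ with $\sum_k\chi(t_k\lambda)=1$ for $\lambda>0$. Then $\varphi(\Lambda)$ has the form (1.2) with $S_k=F_k(R_k)$, where
$$F_k\big((1+\lambda^2)^{-1}\big)=t_k^m\varphi(\lambda/t_k)\,\chi(\lambda)\,\lambda^{-4}(1+\lambda^2)^4.$$
The $F_k$ are supported in $[1/5,4/5]$ and uniformly bounded in $C^2$. By Plancherel's theorem, $\int|\xi\widehat F_k(\xi)|\,d\xi\lesssim1$.

Duhamel's formula and (5.4) give
$$\|[e^{i\xi R_k},f]\|\le|\xi|\,\|[R_k,f]\|\le|\xi|\,t_k\|\nabla f\|_\infty.$$
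By Fourier inversion, $\|[S_k,f]\|\lesssim t_k\|\nabla f\|_\infty$, and Theorem B applies.

The second estimate follows from Theorem A and the identity $[\mathcal R,f]\Lambda u=u\nabla f-\mathcal R[\Lambda,f]u$. ∎

Suppose now that $L$ has compact resolvent, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Let $d$ be a metric on $M$ such that every bounded real $d$-Lipschitz function $f$ lies in $\mathrm{Lip}$, with $\|\nabla f\|_\infty\le\operatorname{Lip}_d(f)$.

**Corollary 5.** *Suppose that $\|T\|\le\kappa$ and $\|[T,f]\Lambda\|\le\kappa\operatorname{Lip}_d(f)$ for all such $f$. Let $\psi$ be bounded and real, with $|\psi(x)-\psi(y)|\le d(x,y)^\gamma$ and $0<\gamma\le1$. Then*
$$s_n([T,\psi])\le3\kappa\,\lambda_n^{-\gamma/2}\qquad\text{whenever }\lambda_n>0.$$
*For $T=\mathcal R$, and for the multipliers of Corollary 4 with $m=0$, one can take $\kappa$ absolute.*

*Proof.* Put $r=\lambda_n^{-1/2}$ and
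$$f(x)=\inf_y\big(\psi(y)+r^{\gamma-1}d(x,y)\big).$$
Then $\operatorname{Lip}_d(f)\le r^{\gamma-1}$ and $0\le\psi-f\le r^\gamma$. On the orthogonal complement of the first $n-1$ eigenfunctions, $[T,f]$ has norm at most $\kappa r^{\gamma-1}\lambda_n^{-1/2}=\kappa r^\gamma$. Also $\|[T,\psi-f]\|\le2\kappa r^\gamma$. ∎

### The Heisenberg calculus

We finish by checking that (1.1) is a special case. Constants may now depend on the manifold and the operators.

Let $M$ be closed and connected, and let $H$ be a bracket-generating hyperplane bundle spanned by $X_1,\dots,X_r$. Take $\nabla=(X_1,\dots,X_r)$, and let $d$ be the Carnot–Carathéodory metric. Bracket generation forces $\nu=\dim M+1\ge4$. Operators between vector bundles reduce to scalar ones by embedding the bundles in trivial bundles.

We use the following standard facts from [BG, Po], recalled in [GG, §2].

1. $\Psi_H^*$ is a filtered algebra, and $\Psi^0_H$ acts boundedly on $L^2$. The operator $L$ has a two-sided parametrix $G\in\Psi_H^{-2}$. Its eigenfunctions are smooth, and $\lambda_n\asymp n^{2/\nu}$ for large $n$. Balls of radius $t$ have measure $O(t^\nu)$.

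2. Let $z=z(x,y)=(z_0,z')$ be privileged coordinates of $y$ centred at $x$. Then $\|z\|:=(z_0^2+|z'|^4)^{1/4}\asymp d(x,y)$. Modulo a smooth kernel, an operator in $\Psi_H^{-3}$ has a kernel that is a finite sum of compactly supported terms $\mathsf k(x,z(x,y))$ with
$$|\partial_x^a\partial_{z_0}^l\partial_{z'}^b\mathsf k(x,z)|\le C_{a,l,b}\|z\|^{s-2l-|b|},\qquad s=3-\nu.\tag{6.1}$$
This follows from the kernel expansion in [Po, Proposition 3.1.16], since $-\nu<s<0$.

Let $D\in\Psi_H^1$ and put $E=GDG\in\Psi_H^{-3}$. Then $D-LEL$ is smoothing.

In the variables $(x,z)$, a horizontal field acting in $x$ or in $y$ is a smooth vector field whose $\partial_{z_0}$-coefficient vanishes at $z=0$. Indeed, $z_0(x,x)=0$, and $d_yz_0$ annihilates $H_x$ at $y=x$. Each such field therefore preserves the estimates (6.1), with $s$ lowered by one.

Cutting the kernels with $\chi(\|z\|/t_k)$, where $\chi$ is as in Corollary 4, gives a norm-convergent decomposition
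$$E=E_\infty+\sum_{k\le k_0}t_k^3E_k.$$
Here $E_\infty$ is smoothing. Each $E_k$ has a smooth kernel supported where $d(x,y)\lesssim t_k$, and its horizontal derivatives of order $j$ are $O(t_k^{-\nu-j})$. Hence
$$S_k=(1+t_k^2L)^2E_k(1+t_k^2L)^2$$
has a kernel of size $O(t_k^{-\nu})$, supported in the same region. So (1.3) holds up to a constant factor. Moreover,
$$t_k^{-1}Q_kS_kQ_k=t_k^3LE_kL.$$
Thus $D$ is an operator of the form (1.2) with $m=1$, plus a smoothing operator. Theorem B gives the first estimate in (1.1).

For $T\in\Psi_H^0$, apply this estimate to $TX_j^*\in\Psi_H^1$ in the identity
$$[T,f]X_j^*=[TX_j^*,f]+T\circ(X_jf).$$
Since $\Lambda=\nabla^*\mathcal R$ on $\mathcal S$, and we may subtract a constant from $f$, we get $\|[T,f]\Lambda\|\le C_T\operatorname{Lip}_d(f)$. Corollary 5 and the Weyl law give the second estimate in (1.1), with a constant independent of $\gamma$.
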